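\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\lf{{\mathrm l}}
\def\rt{{\mathrm r}}

\title{Multicyclic orders, treewidth and the genus of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the {\bf genus distribution} of a graph with $m$ edges and
treewidth $k$ can be computed in time $m^{O(k^2)}$, with no restriction on the
degrees. The same holds for non-orientable embeddings, and embeddings of a given
genus can be constructed and sampled uniformly. The exponent is {\bf optimal}:
under the Exponential Time Hypothesis, even the orientable genus cannot be found
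in time $m^{o(k^2)}$. Our starting point is Markl's description of ribbon graphs
with legs by multicyclic orders.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A cellular embedding of a connected graph in an oriented surface is given by a
cyclic order of the half-edges at each vertex. The {\em genus
distribution\/}~\cite{GF} counts these rotation systems by their genus. The
smallest genus that occurs is the orientable genus of the graph. Finding it is
NP-hard~\cite{Th}, so it is natural to turn to graphs of bounded treewidth.

Gross~\cite{Gr} computed the genus distribution in quadratic time when both the
treewidth and the degree are bounded. For unbounded degree there are results on
special families, such as bouquets~\cite{GRT}. To our knowledge, it has remained
open whether bounded treewidth alone gives a polynomial algorithm.

For the minimum genus, Kawarabayashi, Mohar and Reed~\cite{KMR} announced a
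linear time algorithm for bounded treewidth, in answer to a question of
Robertson. We know of no full version of that extended abstract. Orientability
matters here. Archdeacon showed that the non-orientable genus is almost additive
over small vertex separators, while the orientable genus is not~\cite{A1,A2}.

A clue comes from operad theory. Markl~\cite{Ma} proved that the modular envelope
of the terminal non-$\Sigma$ cyclic operad is the terminal non-$\Sigma$ modular
operad, reformulating results of~\cite{CL,Do}. In plain terms, a connected ribbon
graph with legs enters all further gluings only through its genus and a {\em
multicyclic order}, the cyclic arrangement of its legs on the boundary circles.
One can therefore forget the interior of a partial embedding. The face words
of~\cite{Gr,GKMT} carry similar information. However, there are far too many
multicyclic orders when a separator contains vertices of large degree, and the
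obvious way to merge them is wrong, see Example~\ref{dead}.

Our {\bf aim} is to overcome this obstacle. We split every vertex into a
symmetric and an antisymmetric part. After that, a multicyclic order matters only
through the numbers of its consecutive pairs, up to a sign. The {\bf main
results} are Theorems~\ref{upper} and~\ref{lower}. The first computes the genus
distribution in time $m^{O(k^2)}$. The second shows that the orientable genus is
W[1]-hard with respect to pathwidth, and that the exponent $k^2$ is optimal under
the Exponential Time Hypothesis (ETH). In particular, unless ETH fails, the
linear bound of~\cite{KMR} cannot hold for the {\em orientable\/} genus.
Theorem~\ref{lower} says nothing about the Euler genus.

Two ingredients are classical. Lemma~\ref{filter} is a form of the expansion of
the class of full cycles in hook characters, which underlies the enumeration of
one-vertex maps~\cite{Ja,GRT}. It is also the cancellation of loops between
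bosons and fermions used in~\cite{PS}. Lemma~\ref{elim} rests on Jucys'
factorization of the symmetrizer~\cite{Ju}. The new point is that these identities,
applied at all vertices, compress multicyclic orders in a way compatible with
gluing.

\subsection*{Perspectives}
Our lower bound comes from the choice of orientations of subgraphs, and has no
evident non-orientable analog. We do not know whether the exponent $k^2$ is
needed to count non-orientable embeddings. We also do not know whether the genus
distribution is computable in polynomial time for bounded clique-width.

\subsection*{Notations and conventions}
Graphs are finite, have at least one edge, and may have loops and multiple
edges. Embeddings are cellular. Permutations are composed from right to left.
The letter $x$ is an indeterminate that counts faces.

\subsection*{Assumptions}
No operad theory is used in the proofs. The standard facts about embeddings,
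treewidth and complexity that we need are stated in the Appendix.

\section{Multicyclic orders and a first attempt}

To treat orientable and non-orientable embeddings together, we record the two
sides of a leg separately.

\begin{definition}
A {\em wiring\/} $w$ consists of a finite set $D$ of {\em darts}, each based at
some vertex, and a perfect matching of the set $D\times\{\lf,\rt\}$ of {\em
flags}. The matched pairs are the {\em wires}. The {\em support\/} of $w$ is the
set of vertices at which its darts are based. The {\em product\/} of wirings is
their disjoint union.

A permutation $\pi$ of $D$ {\em links\/} each flag $(h,\rt)$ to $(\pi h,\lf)$.
Wires and links together form closed loops, whose number we denote by
$\lambda(w,\pi)$. We call $\pi$ a {\em rotation system\/} if its cycles are
exactly the sets of darts based at the individual vertices, and put
\[
R(w):=\sum_{\pi\text{ a rotation system}}x^{\lambda(w,\pi)} .
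\]
\end{definition}

Products and $R$ are extended linearly to $\mathbb Z[x]$-combinations of wirings.

\begin{example}\label{edges}
An edge $e$ with half-edges $h,h'$ gives two wirings. The untwisted wiring $w_e$
joins $(h,\lf)$ to $(h',\rt)$ and $(h,\rt)$ to $(h',\lf)$. The twisted wiring
$\widetilde w_e$ joins $(h,\lf)$ to $(h',\lf)$ and $(h,\rt)$ to $(h',\rt)$. For
the edges of a graph $G$, the loops are the boundaries of the faces. Hence
\begin{equation}\label{two}
R\Big(\prod_e w_e\Big)\quad\text{and}\quad
R\Big(\prod_e (w_e+\widetilde w_e)\Big)
\end{equation}
count the rotation systems and the embedding schemes of $G$, respectively, by the
number of faces.
\end{example}

\begin{remark}
If every wire joins an $\lf$-flag to an $\rt$-flag, then $w$ is a permutation of
$D$, that is, a decomposition of $D$ into cyclically ordered sets. This is a
multicyclic order in the sense of~\cite{Ma}. Its empty components, the finished
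faces, are recorded here by powers of $x$. The genus need not be recorded, since
Euler's formula recovers it at the end.
\end{remark}

The following operation merges two boundary circles or cuts one in two, as do
the operations on multicyclic orders in~\cite{Ma}.

\begin{definition}
Let $h,h'$ be darts of $w$ based at the same vertex, possibly equal. The {\em
splice\/} $w/(h,h')$ is obtained as follows. Link $(h,\rt)$ to $(h',\lf)$ and
remove these two flags. If they were joined by a wire, discard it and multiply by
$x$. Otherwise fuse their two wires into one. Finally, if $h'\ne h$, rename
$(h,\lf)$ as $(h',\lf)$. The result is $1$ or $x$ times a wiring with darts
$D\setminus\{h\}$.
\end{definition}

\begin{lemma}\label{splice}
Deleting $h$ from its cycle is a bijection $\pi\mapsto\pi'$ from the permutations
of $D$ with $\pi h=h'$ to the permutations of $D\setminus\{h\}$. If
$w/(h,h')=x^c\,w'$, then $\lambda(w,\pi)=c+\lambda(w',\pi')$.
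\end{lemma}

\begin{proof}
The inverse inserts $h$ just before $h'$, or as a fixed point if $h'=h$. The link
of $\pi$ from $(h,\rt)$ is the one used in the splice. If $h'\neq h$, the link
from $(\pi^{-1}h,\rt)$ to $(h,\lf)$ becomes, after the renaming, the link of
$\pi'$ from $(\pi^{-1}h,\rt)$ to $(h',\lf)$. The other links are unchanged.
\end{proof}

Repeated splicing eliminates a vertex, so one may try to evaluate~\eqref{two}
vertex by vertex, keeping a table of the wirings that arise.

\begin{example}\label{dead}
Let a vertex $c$ be joined by $n$ edges to $a$ and by $n$ edges to $b$.
Eliminating $c$ produces all cyclic words with $n$ letters $a$ and $n$ letters
$b$. The table is thus exponentially large although its support has two vertices.

One would like to remember only how many wires run between any two vertices. This
{\bf fails}. Take two darts $h,h'$ at a single vertex. Let $w_1$ be the
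multicyclic order $(h)(h')$ and $w_2$ the multicyclic order $(h\,h')$. Each has
two wires from the vertex to itself, yet $R(w_1)=x$ and $R(w_2)=x^2$. The reason
is that the full cycles at a vertex do not form a group.
\end{example}

\section{Coloured wirings}

In this section we replace the sum over full cycles by sums over groups.

\begin{definition}
In a {\em coloured wiring}, some darts are declared positive or negative. The
{\em port\/} of such a dart is the pair formed by its vertex and its colour. If
all darts are coloured, put
\[
Z(w):=\sum_{\pi}\chi(\pi)\,x^{\lambda(w,\pi)},
\]
where $\pi$ runs over {\em all\/} permutations of the darts that preserve ports,
and $\chi(\pi)$ is the sign of the restriction of $\pi$ to the negative darts.

In general, $Z$ is defined by expanding each uncoloured dart by the rule
\begin{equation}\label{expand}
Z(w)=Z(w_+)-Z(w_-),
\end{equation}
where $w_\pm$ is $w$ with that dart coloured $\pm$.
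\end{definition}

\begin{lemma}\label{filter}
Suppose that at each vertex in the support of $w$ exactly one dart, the {\em
root}, is coloured, and that it is positive. Then $Z(w)=R(w)$.
\end{lemma}

\begin{proof}
Expand all uncoloured darts and fix a permutation $\pi$ preserving vertices. It
contributes for exactly those colourings which are constant on its cycles and
positive on the roots. A negative cycle of length $j$ gives the factor $(-1)^j$
from~\eqref{expand} and $(-1)^{j-1}$ from $\chi$, hence $-1$ in total. The
coefficient of $x^{\lambda(w,\pi)}$ contributed by $\pi$ is therefore the product
of $1-1$ over the cycles that contain no root. It is $1$ if $\pi$ is a rotation
system, and $0$ otherwise.
\end{proof}

\begin{definition}
The {\em label\/} of a flag of a coloured dart is its port together with its side
$\lf$ or $\rt$. A flag of an uncoloured dart is its own label. The {\em type\/}
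of a coloured wiring is the multiset of the unordered pairs of labels at the ends
of its wires.
\end{definition}

\begin{lemma}\label{compress}
Let $w$ and $w'$ have the same type. Then there is a sign $\epsilon$, computable
in polynomial time, such that $Z(w'u)=\epsilon\,Z(wu)$ for every coloured wiring
$u$.
\end{lemma}

\begin{proof}
Pairing wires with equal labels gives a bijection from the flags of $w$ to those
of $w'$ that preserves labels and wires. In particular, the two wirings have
equally many darts at each port. Renaming darts does not affect $Z$, so we may
assume that they have the same darts, with the same ports. The bijection then
reads
\[
(h,\lf)\mapsto(\alpha h,\lf),\qquad (h,\rt)\mapsto(\beta h,\rt),
\]
for some permutations $\alpha,\beta$ that preserve ports and fix the uncoloured
darts. Extend them by the identity to the darts of $u$.

The bijection carries the links of $\pi$ to the links of $\alpha\pi\beta^{-1}$, so
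\[
\lambda(w'u,\alpha\pi\beta^{-1})=\lambda(wu,\pi).
\]
Fix any colouring of the uncoloured darts. The permutations that preserve ports
form a group containing $\alpha$ and $\beta$, and $\chi$ is a character of this
group. The claim follows with $\epsilon=\chi(\alpha)\chi(\beta)$, which does not
depend on $u$ or on the colouring.
\end{proof}

To {\em compress\/} a linear combination of coloured wirings means to keep one of
its terms of each type, and to add the coefficients of the others to it with the
signs of Lemma~\ref{compress}. Compressing one factor of a product does not
change the value of $Z$.

\begin{example}
Return to $w_1,w_2$ of Example~\ref{dead}, with root $h$. If $h'$ is positive,
they have the same type, and both evaluate to $x+x^2$. If $h'$ is negative, their
types differ, and they evaluate to $x^2$ and $x$, respectively.
Rule~\eqref{expand} now gives the correct values $x$ and $x^2$.
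\end{example}

\begin{lemma}\label{elim}
Let all darts of $w$ and $u$ be coloured. Let $h$ be a dart of $w$, and suppose
that $u$ has no dart at the vertex of $h$. Then
\[
Z(wu)=Z\big(w/(h,h)\cdot u\big)\pm\sum_{h'}Z\big(w/(h,h')\cdot u\big),
\]
where $\pm$ is the colour of $h$, and $h'$ runs over the other darts of $w$ with
the same port as $h$.
\end{lemma}

\begin{proof}
Sort the permutations $\pi$ by $h'=\pi h$ and apply Lemma~\ref{splice}. If
$h'=h$, then $\chi(\pi)=\chi(\pi')$. Otherwise $\pi$ and $\pi'$ differ by a
transposition within the port of $h$, which changes $\chi$ exactly when $h$ is
negative.
\end{proof}

\section{Genus distributions}

The main result of this section is:

\begin{theorem}\label{upper}
Let $G$ be a connected graph with $m\ge2$ edges and treewidth at most $k$, where
$k\geq1$. The following can be done in time $m^{O(k^2)}$.
\begin{itemize}
\item[(i)] Compute the number of rotation systems of $G$ of each genus, and the
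number of non-orientable embedding schemes of each Euler genus.
\item[(ii)] Construct a member of any one of these classes that is non-empty.
Given a source of uniform random integers, the member can be chosen uniformly.
\end{itemize}
\end{theorem}

For part (ii) we need to count more general objects than graphs.

\begin{proposition}\label{count}
Let $w_1,\dots,w_s$ be uncoloured wirings, or sums of two wirings with the same
darts, on disjoint non-empty sets of darts, with $M\geq2$ darts in total. Let $H$
be a graph in which the support of each $w_i$ is a clique. Given an ordering of
the vertices of $H$ of width at most $k$, where $k\ge1$, one can compute
$R(w_1\cdots w_s)$ in time $M^{O(k^2)}$.
\end{proposition}

\begin{proof}
Choose a root at each vertex that carries darts, and make it positive. By
Lemma~\ref{filter}, we must evaluate $Z$. We keep a list of factors and modify it
without changing the value of $Z$ on their product.

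Consider the fully coloured wirings with at most $M$ darts, supported in a given
set of at most $k+1$ vertices. Their flags have at most $4k+4$ labels, and they
have at most $M$ wires. The number of their types is thus at most
\[
T:=(M+1)^{(4k+4)^2}.
\]

\smallskip\noindent{\bf Step 1: colouring.} Treat each wiring in each $w_i$
separately. Its support is a clique, so it has at most $k+1$ vertices. Its wires
and the pairs $\{(h,\lf),(h,\rt)\}$ form disjoint cycles. Visit the darts along
these cycles, one cycle after another. Expand each non-root dart
by~\eqref{expand} when it is visited, and then compress.

At any moment all terms are colourings of the same wiring. The wires between
unvisited darts have the same labels in all terms. At most two wires join a
visited dart to an unvisited one, and each has at most two possible pairs of
labels. The remaining wires are fully coloured. So at most $4T$ terms survive each
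compression. At the end, each factor is fully coloured and, after a last
compression, has at most $T$ terms.

\smallskip\noindent{\bf Step 2: elimination.} Process the vertices in the given
order, deleting each from $H$ and making its neighbours pairwise adjacent. We
maintain the property that each factor is supported in a clique of the current
graph.

Let $v$ be the next vertex. The factors with darts at $v$ are supported in the
set formed by $v$ and its at most $k$ neighbours. Multiply them, one at a time,
compressing after each multiplication. Each multiplication involves at most $T^2$
terms.

The resulting factor contains all darts at $v$. Apply Lemma~\ref{elim} to one
dart at $v$ in each term, obtaining at most $MT$ terms, and compress. After at
most $M$ such rounds no dart at $v$ is left. The factor is now supported in the
neighbours of $v$, which form a clique once $v$ is deleted.

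\smallskip
At the end every factor is a polynomial in $x$ times the empty wiring, and the
product of these polynomials is the answer. All polynomials that occur have
degree at most $M$. Compression does not increase the sum of the absolute values
of the coefficients, so this sum never exceeds $2^s2^MM^M$. Each arithmetic
operation therefore takes polynomial time. The total time is
$T^{O(1)}M^{O(1)}=M^{O(k^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}(i)]
Find an ordering of width at most $k$, and apply Proposition~\ref{count} with
$H=G$ to both polynomials in~\eqref{two}. Euler's formula converts the number of
faces to the genus. If $G$ has $n$ vertices, the number of orientable schemes
with $f$ faces is $2^{n-1}$ times the number of rotation systems with $f$ faces.
Subtracting it from the number of all schemes with $f$ faces leaves the
non-orientable ones.
\end{proof}

Because of the signs, one cannot simply trace an embedding back through the
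tables. We use the counting algorithm as an oracle instead.

\begin{proof}[Proof of Theorem~\ref{upper}(ii)]
Suppose first that each edge has been declared twisted or untwisted, and that we
want a rotation system with $f$ faces. Keep a list of uncoloured wirings,
initially those of the edges, and process the vertices in the given order.

At the vertex $v$, let $w$ be the product of the wirings with darts at $v$, and
$u$ the product of the others. Pick a dart $h$ at $v$. If it is the only one,
then $R(wu)=R(w/(h,h)\cdot u)$, and we replace $w$ by $w/(h,h)$. Otherwise
Lemma~\ref{splice} gives
\[
R(wu)=\sum_{h'\ne h}R\big(w/(h,h')\cdot u\big),
\]
where $h'$ runs over the other darts at $v$. The wiring $w$ is supported in $v$
and its current neighbours. Making this set a clique does not change the width of
the ordering, so Proposition~\ref{count} computes each summand. Choose $h'$ with
probability proportional to the coefficient of $x^f$ in its summand, or choose
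any $h'$ for which this coefficient is non-zero. Replace $w$ by $w/(h,h')$,
retaining the factor $x$ if there is one, and continue.

When no darts remain, reinsert them in the reverse order. By Lemma~\ref{splice},
this gives a rotation system with $f$ faces, which is uniform if the choices were
random. Taking all edges untwisted settles the orientable case.

In the non-orientable case we first decide the edges one at a time. For a partial
decision, Proposition~\ref{count} counts the schemes with $f$ faces that extend
it. The number of orientable ones among them is the number of rotation systems
with $f$ faces times the number of edge cuts compatible with the decision. The
last number is found by linear algebra over $\mathbb F_2$. We thus know the
number of non-orientable extensions, and decide the next edge accordingly. When
all edges are decided, we proceed as above.
\end{proof}

\section{Polygon models and the lower bound}

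The algorithm remembers about $k^2$ counters. We now show that this many counters
already affect the minimum genus.

\begin{theorem}\label{lower}
Consider the problem of deciding, for a simple graph with $n$ vertices and an
integer $g$, whether the orientable genus of the graph is at most $g$.
\begin{itemize}
\item[(i)] The problem is {\rm W[1]}-hard when parameterized by pathwidth.
\item[(ii)] Under {\rm ETH} there is $\delta>0$ such that, for every sufficiently
large $k$, it cannot be solved in time $O(n^{\delta k^2})$ on graphs of pathwidth
at most $k$.
\end{itemize}
\end{theorem}

Since pathwidth is at least treewidth, the same bounds hold for treewidth.

\begin{definition}
A family $A_1,\dots,A_q$ of non-zero $p\times p$ matrices with non-negative
integer entries is {\em balanced\/} if $\sum_r\epsilon_rA_r=0$ for some signs
$\epsilon_r$. Its {\em size\/} is the sum of all entries.
\end{definition}

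We associate a graph to such a family. Take letters $z,y,a_1,\dots,a_p,
b_1,\dots,b_p$. Let $W_r$ be a cyclic word obtained by concatenating, for all $i$
and $j$, $A_r(i,j)$ copies of the block $z\,y\,a_i\,b_j$. Call the letters that
occur in some word {\em hubs}, and let $\eta$ be their number.

We arrange that
\begin{equation}\label{parity}
\eta+q\ \text{ is even.}
\end{equation}
If it is not, add a new letter $a_0$ and two copies of the word $z\,y\,a_0\,b_j$,
for some hub $b_j$. This adds a new row to the matrices and two new members to
the family. The new members must get opposite signs, so balance is unaffected. We
keep the notation $\eta,q$ for the enlarged family. The total length $L$ of the
words is divisible by~$4$.

The graph $G$ contains the hubs as vertices. For each word $W_r=w_1\cdots
w_\ell$, with indices modulo $\ell$, it has further vertices $c$, $u_t$ and $m_t$
for $1\le t\le\ell$, and the vertex $u_t$ is joined to
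\[
c,\quad m_t,\quad w_t,\quad w_{t+1},\quad m_{t+1}.
\]
There are no other edges. The graph $G$ is simple, connected and bipartite, and
has minimum degree at least $2$. It has $\eta+q+2L$ vertices and $5L$ edges.

Removing the hubs and the vertices $c$ leaves disjoint cycles. Put all hubs in
every bag, and sweep each cycle while keeping its vertex $c$ and one vertex of
the cycle in the bag. This shows that the pathwidth of $G$ is at most $\eta+3\le
2p+6$.

Every face of an embedding of $G$ has length at least $4$. By Euler's formula,
the orientable genus of $G$ is at least
\[
g_0:=1-\tfrac12(\eta+q)+\tfrac14L,
\]
with equality if and only if $G$ has an orientable embedding all of whose faces
have length $4$. Reductions based on equality in Euler's bound go back at least
to~\cite{Th}.

\begin{proposition}\label{reduction}
The orientable genus of $G$ equals $g_0$ if and only if the family is balanced.
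\end{proposition}

\begin{proof}[Proof of necessity]
Take a rotation system whose faces all have length $4$. Since there is no vertex
of degree $1$, they are $4$-cycles. We trace faces by leaving each vertex along
the successor of the edge by which we entered it.

The vertex $m_t$ has only the neighbours $u_{t-1}$ and $u_t$. Since $w_{t-1}\ne
w_{t+1}$ and $\ell\geq4$, their other common neighbours are just $c$ and $w_t$.
So each face at $m_t$ passes through $c$ or $w_t$. As $u_t$ has degree $5$, the
two neighbours of $m_t$ in the rotation at $u_t$ are distinct, hence they are $c$
and $w_t$. In the same way, $m_{t+1}$ lies between $c$ and $w_{t+1}$. The
rotation at $u_t$ is therefore
\[
(c,\ m_t,\ w_t,\ w_{t+1},\ m_{t+1})
\]
or its reverse. Call $u_t$ positive in the first case and negative in the second.

If $u_t$ is positive, some face runs through $c,u_t,m_t,u_{t-1}$ and back to $c$.
Then $c$ follows $m_t$ at $u_{t-1}$, so $u_{t-1}$ is positive too. Consequently
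all vertices $u_t$ of the word $W_r$ have the same sign $\epsilon_r$.

A face that passes from $a_i$ through a vertex $u$ to $b_j$ returns from $b_j$
through another vertex $u'$ to $a_i$, and conversely. Passages of the first kind
occur exactly at the positive vertices adjacent to both $a_i$ and $b_j$. Passages
of the second kind occur exactly at the negative ones. Their numbers are equal,
so $\sum_r\epsilon_rA_r(i,j)=0$.
\end{proof}

\begin{proof}[Proof of sufficiency]
Let $\sum_r\epsilon_rA_r=0$. Take a polygon for each word, with corners labelled
by its letters. Orient it so that its boundary reads $W_r$ if $\epsilon_r=+1$,
and the reverse of $W_r$ otherwise.

The directed sides define a circulation on the graph of letters. It vanishes on
each edge $a_ib_j$. The remaining edges $ya_i$, $b_jz$ and $zy$ form a tree, so
it vanishes on them as well. Hence we can pair each side directed from $e$ to
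$e'$ with one directed from $e'$ to $e$, for all hubs $e,e'$. Every such pairing
$\theta$ glues the polygons into a closed oriented surface, possibly
disconnected, whose vertices are labelled by hubs.

Suppose that each hub labels exactly {\em one\/} vertex. Put $c$ at the centre of
its polygon, $u_t$ inside the triangle $c\,w_tw_{t+1}$, and $m_t$ on the radius
$c\,w_t$. Drawing the edges at each $u_t$ inside its triangle embeds $G$. Each
radius lies in two quadrilateral faces and each glued pair of sides in one. These
are all the faces, so the genus is $g_0$.

It remains to find such a pairing. Let $\varphi$ send each side to the next side
of its polygon. The vertices of the surface are the cycles of
$\sigma:=\varphi\theta$, each cycle consisting of the sides that start at the
vertex. Let $\tau$ be a permutation of the sides directed from $e$ to $e'$, and
pair each such side $s$ with $\theta\tau s$ instead of $\theta s$. This replaces
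\[
\begin{aligned}
&\sigma\ \text{ by }\ \sigma\tau&&\text{on the sides starting at the label }e,\\
&\sigma\ \text{ by }\ \sigma\cdot(\theta\tau^{-1}\theta)&&\text{on the sides
starting at the label }e',
\end{aligned}
\]
and changes nothing else.

Let $(e,e')$ be one of $(a_i,y)$, $(b_j,z)$, $(y,z)$, $(z,y)$. Every corner
labelled $e$ is adjacent in its polygon to a corner labelled $e'$. Either the
side between them or its partner is directed from $e$ to $e'$. Thus, for every
pairing, such a side starts at each vertex labelled $e$.

\smallskip\noindent{\bf Step 1.} If two vertices are labelled $e$, a
transposition $\tau$ of two such sides merges them, and affects only the labels
$e$ and $e'$. Do this repeatedly, first for all $(a_i,y)$, then for all
$(b_j,z)$, and then for $(y,z)$. Afterwards each hub other than $z$ labels exactly
one vertex.

\smallskip\noindent{\bf Step 2.} Suppose that at least three vertices are
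labelled $z$. At three of them choose a side directed to $y$. Either of the two
$3$-cycles $\tau$ on these sides merges the three vertices. On the label $y$, the
single cycle of $\sigma$ is multiplied by the $3$-cycle $\theta\tau^{-1}\theta$.
For one of the two choices of $\tau$, the product is again a single cycle. Make
this choice, and repeat until at most two vertices are labelled $z$.

\smallskip
The surface now has $\eta$ or $\eta+1$ vertices, $L/2$ edges and $q$ faces. Its
Euler characteristic is even, and so is $L/2$. By~\eqref{parity}, it has $\eta$
vertices.
\end{proof}

The graph $G$ has $O(S)$ vertices, where $S$ is the size of the family. What
remains are standard encodings into subset sum with several coordinates.

\begin{proof}[Proof of Theorem~\ref{lower}(i)]
Take an instance of Multicoloured Clique with $\kappa$ colours and vertices
$1,\dots,N$. Use a coordinate for each colour $i$, each unordered pair $\{i,j\}$
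and each ordered pair $(i,j)$ of distinct colours. These fit into a $p\times p$
matrix with $p=O(\kappa)$.

A vertex $v$ of colour $i$ gives the matrix with $1$ at $i$ and $v$ at every
$(i,j)$. An edge between $v$ of colour $i$ and $v'$ of colour $j$ gives the matrix
with $1$ at $\{i,j\}$, $N-v$ at $(i,j)$ and $N-v'$ at $(j,i)$. All other entries
are $0$. Let $B$ have $1$ at the coordinates of the first two kinds and $N$ at
those of the third kind. A subfamily has sum $B$ exactly when it consists of the
vertices and edges of a multicoloured clique.

Let $C$ be the sum of all these matrices. We may assume $B\le C$ entrywise, as
otherwise there is no clique. Add the matrices $C+B$ and $2C-B$. The total is now
$4C$, so the two new matrices get opposite signs in any balancing. The family is
therefore balanced exactly when some subfamily of the original one has sum $B$.
Its size is polynomial in $N$, and Proposition~\ref{reduction} completes the
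reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(ii)]
Fix $k\ge21$ and put $p=\lfloor(k-6)/2\rfloor$, so that $2p+6\le k\le3p$. Take an
instance of Positive 1-in-3-SAT with $\nu$ clauses, in which every variable
occurs. Distribute the clauses among the $p^2$ entries of a matrix, at most
$\lceil\nu/p^2\rceil$ to each. Give each clause its own base $4$ digit in its
entry.

A variable gives the matrix whose digit at a clause is the number of its
occurrences in that clause. Let $B$ have the digit $1$ at every clause. The
matrices of the variables add up to $3B$, and no carries occur in their partial
sums. So the instance is satisfiable exactly when some of them add up to $B$.
This happens exactly when they form, together with $B$, a balanced family.

For fixed $k$, the size of this family is $O(4^{\nu/p^2})$. By
Proposition~\ref{reduction}, an algorithm with running time $O(n^{\delta k^2})$
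would decide the instance in time
\[
4^{\nu/p^2}\nu^{O(1)}+O\big(2^{18\delta\nu}\big),
\]
where the first term accounts for building $G$. Let $\delta_0$ be the constant of
the Appendix and take $\delta=\delta_0/18$. For $k$ so large that
$2/p^2<\delta_0$, this contradicts ETH.
\end{proof}

\appendix
\section{Embeddings, treewidth and complexity}

The following facts about embeddings can be found in~\cite[Chapters 3 and
4]{MT}. An {\em embedding scheme\/} of a connected graph is a rotation system
together with a set of twisted edges. It defines an embedding in a closed surface
of Euler genus $2-n+m-f$, where $n$, $m$ and $f$ are the numbers of vertices,
edges and faces. The surface is orientable exactly when the twisted edges form an
edge cut, possibly empty. In that case its genus is half its Euler genus. There
are $2^{n-1}$ edge cuts. Reversing the rotations on one side of a cut and
untwisting its edges does not change the number of faces.

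Given an ordering of the vertices of a graph, delete them in turn, each time
making the neighbours of the deleted vertex pairwise adjacent. The {\em width\/}
of the ordering is the largest number of neighbours that a vertex has when it is
deleted. The {\em treewidth\/} is the least width of an ordering. If it is at
most $k$, an ordering of width at most $k$ can be found in time
$n^{O(k)}$~\cite{ACP}. A {\em path decomposition\/} is a sequence of vertex sets,
the bags, such that each edge lies in a bag and the bags containing any given
vertex form a non-empty interval. The {\em pathwidth\/} is the least possible
size of a largest bag, minus one.

{\em Multicoloured Clique\/} asks whether a graph whose vertices have $\kappa$
colours contains a clique with one vertex of each colour. It is W[1]-hard with
parameter $\kappa$~\cite[Chapter 13]{Cy}.

{\em Positive 1-in-3-SAT\/} asks, for a list of triples of variables, whether some
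assignment makes exactly one member of each triple true. The sparsification
lemma~\cite{IPZ} and the standard linear-size reduction from 3-SAT give the
following consequence of ETH, cf.~\cite[Chapter 14]{Cy}. There is $\delta_0>0$
such that instances with $\nu$ clauses cannot be decided in time
$O(2^{\delta_0\nu})$.

\end{document}
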